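\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Aug}{\operatorname{Aug}}
\newcommand{\Au}{\mathsf{Au}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\bp}{\mathbf p}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title[Augmentation polynomials of mutant knots]{Augmentation polynomials of mutant knots\\ and the Aganagi\'c--Vafa conjecture}
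\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the conjecture that the augmentation polynomial of a knot is the classical limit of the recursion for its antisymmetrically, or symmetrically, colored HOMFLYPT polynomials. We construct arbitrarily large families of mutant knots which share these colored polynomials but have pairwise different augmentation polynomials. The difference persists after discarding multiplicities and factors that do not involve the longitude. Thus the inclusions of ideals established by Webster and Zaimi cannot both be equalities. We also show that the evaluation map on their HOMFLYPT difference module is not injective.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{WZ}, Webster and Zaimi study a module $\mathsf H_q(K)$ over a quantum torus, built from webs on a knot $K$. They prove that at $q=1$ it becomes the abelianized degree $0$ knot contact homology of $K$. Their goal is a conjecture that comes from large $N$ duality \cite{AV,AENV}, stated for knots in \cite[\S5]{Ng14}: the augmentation polynomial should be the classical limit of a recursion for colored HOMFLYPT polynomials.

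To state it, let $P_K(m)\in\C(q)[g^{\pm1}]$ be the HOMFLYPT invariant of $K$ colored by the $m$th exterior power. Let $\nu$ act by $q^m$, and let $\Lambda$ replace $m$ by $m-1$. The operators in $\nu,\Lambda$ that annihilate $P_K$ form a left ideal $I'_q(K)$, which is nonzero by \cite{GLL}. We set $q=1$ and change variables by
\[
\mu=\nu^{-2},\qquad U=g^{-2},\qquad \lambda=-g^{-1}\Lambda^{-1}.
\]
On the other side, the augmentation ideal $\Au_K$ is the kernel of the map from $\C[\lambda^{\pm1},\mu^{\pm1},U^{\pm1}]$ to abelianized knot contact homology. The augmentation polynomial $\Aug_K$ is the reduced equation of the two-dimensional part of its zero set.

For example, the unknot satisfies
\[
(\nu-\nu^{-1})P(m)=(qg\nu^{-1}-q^{-1}g^{-1}\nu)P(m-1).
\]
At $q=1$ this reads $\lambda=(U-\mu)/(1-\mu)$, which is the augmentation variety of the unknot. The conjecture asserts such an agreement for every knot. In its weakest form as an equality, it says that the classical limit of $I_q'(K)$ and the polynomial $\Aug_K$ have the same zeros $\lambda$ over an algebraic closure of $\C(\mu,U)$.

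Let $I_q(K)\subset I_q'(K)$ be the annihilator of the class of $K$ in $\mathsf H_q(K)$, and let $I(K)$ be its classical limit. The main theorem of \cite{WZ} gives $I(K)\subset\Au_K$, and \cite[\S3.4]{WZ} conjectures that both inclusions are equalities. We show that no procedure at all recovers $\Aug_K$ from the sequence $P_K$.

\begin{itheorem}\label{th:intro}
For every $k\ge2$ there are knots $K_1,\dots,K_k$, related by sequences of Conway mutations, with the following properties.
\begin{enumerate}
\item They have the same HOMFLYPT invariants for all antisymmetric and all symmetric colors.
\item Each $\Aug_{K_i}$ has an irreducible factor of degree one in $\lambda$ which divides no $\Aug_{K_j}$ with $j>i$.
\end{enumerate}
\end{itheorem}

These knots all have the same ideal $I'_q$, so we obtain:

\begin{icorollary}
At most one of $K_1,\dots,K_k$ satisfies the Aganagi\'c--Vafa conjecture, even in the weak form above. At most one satisfies both $I_q(K)=I'_q(K)$ and $I(K)=\Au_K$. Each conjecture therefore fails for infinitely many knots.
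\end{icorollary}

The remaining conjecture of \cite[\S2.6]{WZ} says that the evaluation map $\ev$, from $\mathsf H_q(K)$ to sequences, is injective. It fails for the granny knot (Theorem~\ref{th:ev}).

There are two things we do not prove. Our knots belong to an explicit family, but we give no numerical value for the ``sufficiently large'' parameters. We also do not decide whether the recursion has too many factors or too few. In particular, the assertion that $\Aug_K$ merely \emph{divides} the classical limit remains open.

The conjecture has been checked in examples, see for instance \cite{FGS}, and Hock and Shadrin \cite{HS} recently quantized the augmentation curve of every torus knot. The closest negative result is that of Li, Li and Sun \cite{LLS}, who disprove the AJ conjecture for Whitehead doubles of torus knots. Their theorem concerns the colored Jones polynomial and the $SL_2$ $A$-polynomial, and does not address generic $U$. They analyze a recursion directly, whereas we never compute one. Knot contact homology itself was known to distinguish mutants \cite{Ng08}, but $\Aug_K$ retains only a small part of it.

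The proof uses a chain of twist regions, which can be permuted without changing $P_K$ \cite{MC}. Certain augmentations are reducible on the Conway spheres of the chain, and each twist region either preserves or reverses the direction of the resulting extension. The two kinds of reversal must alternate, and this constraint depends on the order of the chain. We close the chain with a fixed braid that accepts almost every extension class. We then add many twists, and use heights to separate these augmentations from all others. The role of reducible representations in mutation is familiar from the $SL_2$ case \cite{CL,Ti}, and the height argument is modeled on \cite{BMZ}.

The main symbols are indexed after Section~\ref{sec:mutants}.

\section{Augmentations of tangles}

\subsection{Background on knot contact homology}
Let $F$ be an algebraic closure of $\C(\mu,U)$. A \emph{datum} on $n$ strands is a family $a=(a_{ij})_{i\ne j}$ of elements of $F$. Let $A_+$ and $A_-$ be the upper and lower unitriangular matrices with these entries, and put
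\[
A=A_+-\mu A_-,\qquad \hat A=UA_+-\mu A_-.
\]

\begin{definition}
A \emph{move} from $a$ to $a'$ is a pair $(P,Q)$ of invertible matrices with $PA_\pm Q=A'_\pm$. It is \emph{closed} if $PA=\hat A$ and $\hat AQ=A$.
\end{definition}

Moves can be inverted and composed. We read words from left to right, and call $a$ the bottom and $a'$ the top. A move on consecutive strands extends by the identity to the other strands. An invertible diagonal matrix $D$ gives the move $(D,D^{-1})$. The braid generator $\sigma_i$ gives the move
\[
P=\mat{-a_{i+1,i}}110,\qquad Q=\mat{-a_{i,i+1}}110
\]
on the strands $i,i+1$. For a braid $\beta$, these compose to Ng's matrices $(\Phi^L_\beta,\Phi^R_\beta)$, evaluated at $a$.

A diagonal move commutes past $\sigma_i$ if two of its entries are exchanged. So any word in braid generators and diagonal moves equals a braid $\beta$ followed by a single $D$. We say that it has \emph{type} $\beta$ and \emph{weight} $\det D$. Let $\Sigma(\beta)\subset F^\times$ be the set of weights of closed moves of type $\beta$.

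Suppose that $\beta\in B_n$ has writhe $\mathrm{wr}$ and closes to a knot $K$. By \cite[Th.~1.3]{EENS}, in the conventions of \cite[\S3.1]{WZ}, the $F$-valued augmentations of $K$ are the closed moves of type $\beta$ with
\[
D=\operatorname{diag}(\lambda\mu^{\mathrm{wr}}U^{(n-\mathrm{wr}-1)/2},1,\dots,1).
\]
Conjugation by a diagonal move turns $D$ into any other diagonal matrix with the same determinant. Hence the values of $\lambda$ form the set
\begin{equation}\label{eq:roots}
\mu^{-\mathrm{wr}}U^{(\mathrm{wr}+1-n)/2}\,\Sigma(\beta).
\end{equation}

\begin{lemma}\label{lem:closed}
If a move satisfies $PA=\hat A$, then it is closed, $a'=a$, and $P=(U-M)(1-M)^{-1}$, where $M=\mu A_-A_+^{-1}$. A cyclic permutation of a closed word is closed.
\end{lemma}
\begin{proof}
Since $(P-1)A=(U-1)A_+$, the matrix $A$ is invertible. The formula for $P$ follows from $A=(1-M)A_+$ and $\hat A=(U-M)A_+$. So $P$ commutes with $M$, which gives $A'_-(A'_+)^{-1}=A_-A_+^{-1}$. By uniqueness of triangular factorization, $a'=a$. Then $\hat AQ=PAQ=A$. For the last claim, multiply $PA=\hat A$ on the left and right by the two matrices of the first letter.
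\end{proof}

The next lemma uses the standard argument for the $A$-polynomial \cite{CCGLS}, with pseudo-reflections as in \cite{Ng14,Co}. A stronger statement has been announced by Dimitroglou Rizell and Legout (see \cite[\S3.2]{WZ}). We include a proof of what we need.

\begin{lemma}\label{lem:finite}
The set $\Sigma(\beta)$ is finite for every braid $\beta$. Thus, for a knot, \eqref{eq:roots} is the set of zeros in $F^\times$ of $\Au_K$, and of $\Aug_K$.
\end{lemma}
\begin{proof}
The set is constructible. If it is infinite, there is a closed move over an algebraically closed extension of $F$ whose weight $w$ is transcendental over $F$. Choose derivations $\partial_1,\partial_2$ over $\C(U)$ with $\partial_1\mu=\mu$, $\partial_2\mu=0$ and $\partial_2w=w$.

Let $v_i$ be the columns of $A$, let $\phi_i$ be the coordinate functions, and put $M_i=1-v_i\phi_i$. Then $M_1\cdots M_n=1-AA_+^{-1}=M$. A move acts on the row $v$ of vectors and the column $\phi$ of functionals by $v\mapsto vQ$ and $\phi\mapsto P\phi$. For $\sigma_i$ this is
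\[
(v_i,v_{i+1})\mapsto(M_iv_{i+1},v_i),\qquad(\phi_i,\phi_{i+1})\mapsto(\phi_{i+1}M_i^{-1},\phi_i),
\]
which is Artin's action on $(M_i,M_{i+1})$. Diagonal moves fix each $M_i$. The whole closed move sends $M_i$ to $P^{-1}M_iP$. Hence the $M_i$ and $P$ define a representation $\rho$ of the fundamental group of the mapping torus of $\beta$ on the disk with $n$ holes.

The outer boundary torus has holonomies $M$ and $P$. Each inner torus has a meridian $M_i$, with eigenvalues $\mu,1,\dots,1$. Following $v_i$ once around its component, we find a longitude that multiplies $v_i$ by the product of the entries of $D$ along that component.

The cocycles $u_j=(\partial_j\rho)\rho^{-1}$ give a class $\tr(u_1\cup u_2)$ in degree $2$. It vanishes on the total boundary, which is null-homologous. On one torus we may conjugate $\rho$ to be triangular, with diagonal entries $m_k,l_k$ on the two generators. The class then evaluates, up to orientation, to
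\[
\sum_k\big(\partial_1\log m_k\,\partial_2\log l_k-\partial_2\log m_k\,\partial_1\log l_k\big).
\]
On the outer torus this is zero, because $l_k=(U-m_k)/(1-m_k)$. The inner tori are coherently oriented, and together they contribute $\partial_2\log w=1$. This is a contradiction.
\end{proof}

\subsection{States}
Divide the strands into an initial set $C=\{1,\dots,c\}$ of \emph{open} strands and the remaining set $J$. A move is \emph{closed along $J$} if
\begin{equation}\label{eq:partial}
(PA-\hat A)_{J\bullet}=0,\qquad(\hat AQ-A)_{\bullet J}=0.
\end{equation}
Its \emph{state} is the first of the two matrices
\[
B=\mat{A}{\hat AQ}{PA}{\hat A'},\qquad B^\vee=\mat{\hat A}{\hat AQ}{PA}{A'},
\]
in which every block is restricted to $C\times C$. Note that $B$ determines $B^\vee$. We index rows and columns by the \emph{ends} $1,\dots,c$ (bottom) and $1',\dots,c'$ (top). Define spaces of columns and rows by
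\[
W=\{\xi:(P\xi)_J=\xi_J\},\qquad W^\vee=\{\zeta:U(\zeta Q)_J=\zeta_J\}.
\]
For $i\in C$, put $\xi_{i'}=(P\xi)_i$ and $\zeta_{i'}=(\zeta Q)_i$. For an end $e$, put $\phi_e(\xi)=\xi_e$. Let $v_i$ and $v_{i'}$ be the $i$th columns of $A$ and $\hat AQ$, and set
\[
M_i=1-v_i\phi_i,\qquad M_{i'}=1-U^{-1}v_{i'}\phi_{i'}.
\]

\begin{lemma}\label{lem:state}
The space $W$ has dimension $c$ and contains the $v_e$, and $B_{ef}=\phi_e(v_f)$. The map $\xi\mapsto(\xi_e)$ identifies $W$ with the column space of $B$. The map $\zeta\mapsto(\zeta_e)$ identifies $W^\vee$ with the row space of $B^\vee$, and takes the rows of $\hat A$ and $PA$ indexed by $C$ to the rows of $B^\vee$. On $W$ we have
\begin{equation}\label{eq:product}
M_1\cdots M_c=U\,M_{1'}\cdots M_{c'}.
\end{equation}
\end{lemma}
\begin{proof}
From \eqref{eq:partial} we get $A'_{J\bullet}=(\hat AQ)_{J\bullet}$ and $\hat A'_{\bullet J}=(PA)_{\bullet J}$. It follows that $v_e\in W$, that $A'_{JJ}=A_{JJ}$, and that $(PA)_{CJ}=UA'_{CJ}$. Also $(P-1)_{J\bullet}A=(U-1)(A_+)_{J\bullet}$ has rank $|J|$, so $\dim W=c$.

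Let $E$ and $E'$ be the $C\times C$ blocks of $A_+$ and $A'_+$, and let $E_J$ be their common $J\times J$ block. Let $v$ and $v'$ be the matrices with columns $v_i$ and $v_{i'}$. If $\xi_J=\xi'_J$, then block inversion gives
\begin{equation}\label{eq:block}
\hat AQ(A'_+)^{-1}\xi'-AA_+^{-1}\xi=v'E'^{-1}\xi'_C-vE^{-1}\xi_C-\Xi E_J^{-1}\xi_J,
\end{equation}
where $\Xi=v'E'^{-1}A'_{CJ}-vE^{-1}A_{CJ}$.

Apply this with $\xi=\hat A_{\bullet J}$ and $\xi'=(PA)_{\bullet J}$. The left side vanishes, because $Q(A'_+)^{-1}P=A_+^{-1}$ and $\hat AA_+^{-1}A=AA_+^{-1}\hat A$. The right side is $\Xi(U-E_J^{-1}\hat A_{JJ})=\mu\,\Xi E_J^{-1}(A_-)_{JJ}$. Hence $\Xi=0$.

Now take $\xi\in W$ and $\xi'=P\xi$ in \eqref{eq:block}. We obtain
\begin{equation}\label{eq:resolution}
(U-1)\xi=v'E'^{-1}(P\xi)_C-vE^{-1}\xi_C .
\end{equation}
So the $v_e$ span $W$ and the $\phi_e$ separate its points. Expanding the two products in \eqref{eq:product} also gives \eqref{eq:resolution}.

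For $W^\vee$, apply the same argument to the transposed data and the move $(UQ^T,U^{-1}P^T)$, with $U/\mu$ in place of $\mu$. The matrices $A$ and $\hat A$ become $-\mu^{-1}\hat A^T$ and $-U\mu^{-1}A^T$, so this move again satisfies \eqref{eq:partial}.
\end{proof}

\begin{lemma}\label{lem:rules}
The following operations depend only on the state.
\begin{itemize}
\item[(S1)] Applying a move $(P_1,Q_1)$ on the open strands, starting from the top or from the bottom, preserves \eqref{eq:partial}. It replaces the functionals and vectors at those ends by $P_1\phi$ and $vQ_1$.
\item[(S2)] Adding a straight open strand $0$ on the left amounts to choosing $\xi\in W$ and $\zeta\in W^\vee$, the new column and row of $A$. The new space is $F\oplus W$, and $\phi_0=\phi_{0'}$ is the first coordinate. The vectors at $0,0',i,i'$ are $(1-\mu,\xi)$, $(U-\mu,\xi)$, $(\zeta_i,v_i)$ and $(U\zeta_{i'},v_{i'})$.
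\item[(S3)] The equations \eqref{eq:partial} hold also for an open strand $i$ if and only if the rows $i,i'$ of $B^\vee$ agree and the columns $i,i'$ of $B$ agree.
\end{itemize}
\end{lemma}
\begin{proof}
Both (S1) and (S2) are read off from \eqref{eq:partial}. For (S3), the $i$th row of $PA-\hat A$ lies in $W^\vee$ and the $i$th column of $\hat AQ-A$ lies in $W$. By Lemma~\ref{lem:state}, they vanish exactly when their values at the ends do.
\end{proof}

A \emph{tangle} $T$ is a braid together with a choice of $C$; the strands in $J$ are closed up on the right. Let $\St(T)$ be the set of pairs $(B,w)$ given by the state and weight of a move of type $T$ closed along $J$. This set is constructible. It is stable under \emph{rescaling} an end $e$, which means replacing $(\phi_e,v_e)$ by $(b\phi_e,b^{-1}v_e)$ and multiplying $w$ by $b$ for a top end, or by $b^{-1}$ for a bottom end.

\begin{corollary}\label{cor:replace}
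Suppose that one letter of a closed word is a move on the last $c$ strands with state $B$, and that $(B,w)\in\St(T)$. Then this letter can be replaced by a move of type $T$ and weight $w$, using new strands on the right, so that the word stays closed.
\end{corollary}
\begin{proof}
By (S2) and (S1) the state of the whole word is unchanged. Now apply (S3).
\end{proof}

\begin{lemma}\label{lem:pass}
A move on strands $1,2$ equals $\sigma_2\sigma_1$, followed by the same move on strands $2,3$, followed by $(\sigma_2\sigma_1)^{-1}$.
\end{lemma}
\begin{proof}
Let $r_i$ denote rows and $c_i$ columns, and let $E_\pm$ be the block of $A_\pm$ on strands $1,2$. The braid $\sigma_2\sigma_1$ shifts $r_1,r_2$ and $c_1,c_2$ by one place. Its new first row and column are
\[
r_3-(a_{31},a_{32})E_-^{-1}\binom{r_1}{r_2},\qquad c_3-(c_1,c_2)E_+^{-1}\binom{a_{13}}{a_{23}}.
\]
A move on strands $1,2$ does not change these expressions.
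\end{proof}

\subsection{Two open strands}
From now on $c=2$ unless stated otherwise. We call $(1,1')$ the left pair of ends and $(2,2')$ the right pair. Put $X_i=B_{i'i}$ and $Y_i=B_{ii'}$. By \eqref{eq:product}, we can define
\[
R=M_{1'}^{-1}M_1=UM_{2'}M_2^{-1}.
\]
Since $M_i^{-1}=1+\mu^{-1}v_i\phi_i$ and $M_{i'}^{-1}=1+\mu^{-1}v_{i'}\phi_{i'}$, we have
\begin{equation}\label{eq:R}
\begin{aligned}
\phi_1R^{-1}&=\mu^{-1}\phi_1-(\mu U)^{-1}Y_1\phi_{1'},&
\phi_{1'}R^{-1}&=\mu^{-1}X_1\phi_1+(\mu U)^{-1}(\mu^2-X_1Y_1)\phi_{1'},\\
\phi_{2'}R&=\mu\phi_{2'}+X_2\phi_2,&
\phi_2R&=\mu^{-1}(U-X_2Y_2)\phi_2-Y_2\phi_{2'}.
\end{aligned}
\end{equation}
Also $\det R=U$. If $x$ and $U/x$ are the eigenvalues of $R$, the two expressions for its trace give
\begin{equation}\label{eq:t}
t:=X_1Y_1=X_2Y_2=\mu^2+U-\mu(x+U/x).
\end{equation}

The $2\times2$ block of $B$ or $B^\vee$ on either pair has determinant $t_0-t$, where $t_0=(1-\mu)(U-\mu)$. If $t\ne t_0$, each pair of functionals is thus a basis of $W^*$. The state is then determined by the $X_i$, the $Y_i$, and the \emph{transfer matrix} $\cT$ with $(\phi_1,\phi_{1'})^T=\cT(\phi_2,\phi_{2'})^T$.

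For an invertible $\Theta$ commuting with $R$, let $\Theta\cdot B$ be the matrix obtained by replacing $(\phi_e,v_e)$ by $(\phi_e\Theta^{-1},\Theta v_e)$ for $e=1,1'$. If $\Theta$ is scalar, this is a rescaling that does not change weights.

Let $T^+$ be the braid $T$ shifted one strand to the right. For an integer $p$, define a new tangle by
\[
p\star T=\sigma_2^{-1}\,\sigma_1^p\,T^+\,\sigma_2 .
\]
We mark the state of a move $(P,Q)$ of the two-strand braid $\sigma^p$ by a superscript $\circ$.

\begin{lemma}\label{lem:sum}
Up to rescaling, each element of $\St(p\star T)$ comes from some $(B,w)\in\St(T)$, a move $(P,Q)$ of $\sigma^p$, and a scalar $\ell\in F^\times$, such that
\begin{equation}\label{eq:match}
Y_1=\ell X_2^\circ,\qquad \ell X_1=Y_2^\circ .
\end{equation}
All three states have the same $t$.

If $p=1$ or $t\neq t_0$, each such triple gives exactly one state, of weight $\ell w$. It can be realized on $W$ with the right pair unchanged. Its left entries are $X_1^\circ,Y_1^\circ$, and its left functionals are
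\begin{equation}\label{eq:newleft}
\cT^\circ\,(\ell\phi_{1'}M_{1'},\ \phi_1M_{1'})^T .
\end{equation}
For $p=1$ and $\ell=\mu$, this state is $(R/\mu)\cdot B$.
\end{lemma}
\begin{proof}
Apply (S2) to $B$ with $\xi,\zeta$. Then attach at the bottom the move of $\sigma^p$ that ends at the datum with $A'=\left(\begin{smallmatrix}1-\mu&\zeta_1\\ \xi_1&1-\mu\end{smallmatrix}\right)$. Write $\bar P=P^{-1}$ and $\bar Q=Q^{-1}$. The off-diagonal blocks of $B^\circ$ are $A'\bar Q$ and $\bar P\hat A'$.

The two crossings $\sigma_2^{\mp1}$ carry the middle ends to the third position, without changing their functionals or vectors. By (S3), closing that strand with diagonal entry $\ell$ imposes
\begin{align}
v_{1'}&=\ell(\bar Q_{12}\xi+\bar Q_{22}v_1),& U\zeta_{1'}&=\ell B^\circ_{1'2},\label{eq:col}\\
\ell B^\vee_{1'\bullet}&=U\bar P_{21}\zeta+\bar P_{22}B^\vee_{1\bullet},& \ell\xi_{1'}&=B^\circ_{21'}.\label{eq:row}
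\end{align}
Evaluating the two left-hand equations at the end $1$ gives \eqref{eq:match}. The new left entries are those of $B^\circ$, so $t$ is preserved.

If $p=1$, then $P_{21}=Q_{12}=1$. If $t\ne t_0$, then $P_{21}Q_{12}\neq0$, because the right-pair blocks of $B^\circ$ and $B^{\circ\vee}$ are invertible. So, given \eqref{eq:match}, the left-hand equations determine $\xi\in W$ and $\zeta\in W^\vee$, with the required values of $\xi_1$ and $\zeta_1$. Evaluating them at $1'$ gives
\[
U-\mu=\ell\xi_{1'}\bar Q_{12}+Y_2^\circ\bar Q_{22},\qquad \ell(1-\mu)=\bar P_{21}U\zeta_{1'}+\bar P_{22}\ell X_2^\circ .
\]
We also have the identities
\[
U-\mu=B^\circ_{21'}\bar Q_{12}+Y^\circ_2\bar Q_{22},\qquad 1-\mu=\bar P_{21}B^\circ_{1'2}+\bar P_{22}X_2^\circ .
\]
Comparing them yields the right-hand equations of \eqref{eq:col} and \eqref{eq:row}. This proves existence and uniqueness.

The new space is the subspace of $F\oplus W$ on which the bottom middle functional equals $\ell\phi_{1'}$. It projects isomorphically to $W$. On it, the right pair of $\sigma^p$ has the functionals $(\ell\phi_{1'},\phi_1)$. By the closing conditions, the bottom middle vector projects to $\ell^{-1}v_{1'}$, and the bottom crossing has parameters
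\[
a_{23}=U^{-1}\ell\,\phi_{1'}(v_2),\qquad a_{32}=-(\mu\ell)^{-1}\phi_2(v_{1'}).
\]
So this crossing replaces $(\phi_2,v_2)$ by $(\phi_2M_{1'}^{-1},M_{1'}v_2)$. The top crossing does the same to $(\phi_{2'},v_{2'})$. Transporting everything by $M_{1'}^{-1}$ restores the right pair and gives \eqref{eq:newleft}.

Finally, let $p=1$ and $\ell=\mu$. Before this transport, the left vectors are $v_1$ and $\xi=\mu^{-1}M_1v_{1'}$, and the left functionals are $\phi_1$ and $\mu\phi_{1'}M_1^{-1}$. After it, we have $(R/\mu)\cdot B$.
\end{proof}

Formula \eqref{eq:newleft} is compatible with rescaling either input, provided that $\ell$ is adjusted to keep \eqref{eq:match}. In particular, $\St(1\star T)$ consists of the rescalings of the pairs $((R/\mu)\cdot B,\mu w)$ with $(B,w)\in\St(T)$.

\subsection{Chains}
For a word $\bp=(p_1,\dots,p_m)$ in the letters $\pm3$, put
\[
T_\bp=p_m\star(\cdots\star(p_1\star\sigma^2)).
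\]
We need the states of the individual twist regions. With $s=a_{12}a_{21}$, direct multiplication gives
\[
\begin{array}{c|c|c|c}
p&P&f_p&\hat f_p\\ \hline
1&\left(\begin{smallmatrix}-a_{21}&1\\1&0\end{smallmatrix}\right)&1&\mu\\[3pt]
2&\left(\begin{smallmatrix}1-s&a_{12}\\-a_{21}&1\end{smallmatrix}\right)&1-\mu-s&U-\mu+\mu s\\[3pt]
3&\left(\begin{smallmatrix}-a_{21}(2-s)&1-s\\1-s&a_{12}\end{smallmatrix}\right)&2-s-\mu&\mu(2-s)-U\\[3pt]
-3&\left(\begin{smallmatrix}a_{21}&1-s\\1-s&-a_{12}(2-s)\end{smallmatrix}\right)&\mu(2-s)-1&U(2-s)-\mu
\end{array}
\]
In each case $Q$ is the transpose of $P$ with $a_{12}$ and $a_{21}$ exchanged. For $p=2$ we have $X_1=X_2=f_2$ and $Y_1=Y_2=\hat f_2$. For odd $p$ we have
\begin{equation}\label{eq:odd}
(X_1,Y_1,X_2,Y_2)=(-a_{21}f_p,\ a_{12}\hat f_p,\ a_{12}f_p,\ -a_{21}\hat f_p).
\end{equation}

Let $\Bbbk\subset F$ be the algebraic closure of $\C(U)$. Fix a valuation $\ord$ on $F$ that is trivial on $\Bbbk$ and has $\ord(1-\mu)=1$, and let $\cO$ be its valuation ring.

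\begin{lemma}\label{lem:integral}
For each $t\ne t_0$, there are finitely many elements of $\St(T_\bp)$ with this value of $t$, up to rescaling. If $t$ and $t-t_0$ are units of $\cO$, then each has a representative in which $w$ and the $X_i,Y_i$ are units and $\cT\in GL_2(\cO)$.
\end{lemma}
\begin{proof}
For each twist region, $t$ equals $f_2\hat f_2$ or $-sf_p\hat f_p$. This is a nonconstant polynomial in $s$ over $\cO$ with unit leading coefficient. So there are finitely many choices of $s$, and hence of the state up to rescaling. By \eqref{eq:odd} and \eqref{eq:match}, the pair $(X_1,Y_1)$ is nonzero at every stage of the chain. Thus $\ell$ is always determined, which proves finiteness.

If $t$ and $t-t_0$ are units, then $s\in\cO\setminus\{0\}$, and we may take $a_{12}=1$. Then $B^\circ$ has entries in $\cO$, and its two pair blocks lie in $GL_2(\cO)$. Hence $\cT^\circ\in GL_2(\cO)$, and the $X_i^\circ,Y_i^\circ$ are units. By induction each $\ell$ is a unit, and \eqref{eq:newleft} keeps the transfer matrix in $GL_2(\cO)$.
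\end{proof}

Now let $t=0$, so that $R$ has eigenvalues $\mu$ and $U/\mu$. We say that a pair of ends has \emph{type} $\sX$ if $X_i\neq0$, and type $\sY$ if $Y_i\ne0$. By \eqref{eq:R}, $R$ has unique eigen-functionals of the form
\[
\psi_1=\phi_1+\ast Y_1\phi_{1'},\quad\psi_{1'}=\phi_{1'}+\ast X_1\phi_1,\quad\psi_2=\phi_2+\ast Y_2\phi_{2'},\quad\psi_{2'}=\phi_{2'}+\ast X_2\phi_2,
\]
where $\ast$ stands for a scalar. The eigenvalue is $\mu$ for $\psi_1,\psi_{2'}$ and $U/\mu$ for $\psi_{1'},\psi_2$. So $\psi_{2'}=d\psi_1$ and $\psi_{1'}=d'\psi_2$ for some $d,d'\in F^\times$. The \emph{reduced weight}
\[
\kappa(B,w)=w/(dd')
\]
is invariant under rescaling.

For each of the four choices of left and right type, let $B(r)$ be the matrix with $d=d'=1$ whose nonzero $X_2$ or $Y_2$ equals $1$, and whose nonzero $X_1$ or $Y_1$ equals $r$. Any $(B,w)$ of these types is a rescaling of some $(B(r),\kappa(B,w))$. Put
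\[
z_0=\mu^2/U.
\]
The operation $1\star$ multiplies $d'$ by $z_0$ and $w$ by $\mu$. It therefore acts by
\begin{equation}\label{eq:twist0}
(B(r),\kappa)\longmapsto(B(z_0^{\pm1}r),\ \kappa\,U/\mu),
\end{equation}
where the sign depends only on the left type.

At $t=0$, a twist region lies on one of three \emph{branches}. On the branch $\sX$ we have $\hat f_p=0$, and both pairs have type $\sX$. On the branch $\sY$ we have $f_p=0$, and both pairs have type $\sY$. On the branch $0$, which occurs only for odd $p$, we have $s=0$.

\begin{lemma}\label{lem:alternate}
The states of $T_\bp$ with $t=0$ correspond, up to rescaling, to the labelings of $2,p_1,\dots,p_m$ by branches in which the nonzero labels alternate between $\sX$ and $\sY$. The right type is the first label, and the left type is the last nonzero label. The reduced weight is $(U/\mu)^m$ times the product of the following factors:
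\[
\begin{array}{c|ccc}
&\sX&\sY&0\\ \hline
2&\mu/(U-\mu)&\mu-1&\\
3&\mu^2/(U-\mu)^2&(1-\mu)^2&1\\
-3&U^2/(U-\mu)^2&(1-\mu)^2/\mu^2&1
\end{array}
\]
\end{lemma}
\begin{proof}
By \eqref{eq:match}, a region on the branch $\sX$ can be attached exactly when the left pair has type $\sY$, and it leaves type $\sX$. The branch $\sY$ does the opposite. By \eqref{eq:odd}, the branch $0$ preserves the type. This proves the first two assertions.

In \eqref{eq:newleft}, the right functionals of the new region are $\ell(\mu/U)\phi_{1'}$ and $\phi_1-U^{-1}Y_1\phi_{1'}$. The resulting map $W\to W^\circ$ intertwines $R$ and $R^\circ$ by \eqref{eq:R}, since the new left entries are those of $B^\circ$. Comparing leading terms gives $\psi_2^\circ=\ell(\mu/U)\psi_{1'}$ and $\psi^\circ_{2'}=\psi_1$. So $d$ is multiplied by $d^\circ$, $d'$ by $\ell(\mu/U)d'^\circ$, and $w$ by $\ell$. Thus $\kappa$ is multiplied by $(U/\mu)/(d^\circ d'^\circ)$.

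It remains to compute $1/(dd')$ for a single region, where $(\phi_{1'},\phi_{2'})^T=P(\phi_1,\phi_2)^T$. On the branch $\sX$ we have $\psi_1=\phi_1$ and $\psi_2=\phi_2$, so $d=P_{21}$ and $d'=P_{12}$. On the branch $\sY$ we have $\psi_{1'}=\phi_{1'}$ and $\psi_{2'}=\phi_{2'}$, so $1/d=(P^{-1})_{12}$ and $1/d'=(P^{-1})_{21}$. As $\det P=\pm1$, this gives $1/(dd')=P_{12}P_{21}$. On the branch $0$ we have $P_{12}=P_{21}=1$ and $P_{11}P_{22}=0$, and $d=d'=1$. Substituting the roots of $\hat f_p$ and $f_p$ gives the table.
\end{proof}

\section{Comparison of mutants}\label{sec:mutants}

\subsection{The knots}
Define
\[
\delta_i=(\sigma_2\sigma_1)(\sigma_3\sigma_2)\cdots(\sigma_{i+1}\sigma_i),\qquad
\Gamma_i=\delta_i\,\sigma_{i+2}^{-1}\sigma_{i+1}\sigma_{i+2}^2\,\delta_i^{-1},\qquad
\epsilon=(\sigma_3\sigma_2)(\sigma_4\sigma_3)(\sigma_5\sigma_4)(\sigma_6\sigma_5).
\]
Here $\Gamma_i$ is a copy of the tangle $\Gamma=1\star\sigma=\sigma_2^{-1}\sigma_1\sigma_2^2$ on the strands $1,2$, which uses strand $i+3$ as its closed strand. Fix the braid
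\[
\beta_0=\epsilon^{-1}\,\sigma_2^{-1}\,\Gamma_1\Gamma_2\,\sigma_2^2\,\Gamma_3\Gamma_4\,\sigma_1\,\epsilon\in B_7 .
\]
Let $T_{\bp,n}$ be the result of applying $1\star$ to $T_\bp$ a total of $n$ times. Shift it five strands to the right, so that its open strands are $6,7$, and follow it by $\beta_0$. We write $K(\bp,n)$ for the closure of this braid and $\Sigma(\bp,n)$ for its set $\Sigma$.

\begin{lemma}\label{lem:mutant}
The link $K(\bp,n)$ is a knot. Permuting $\bp$ changes it by Conway mutations. It preserves the writhe, the number of strands, and the HOMFLYPT invariants with antisymmetric or symmetric colors.
\end{lemma}
\begin{proof}
For odd $p$, the tangle $p\star T$ joins its ends in the same way as $T$, and has no new closed component. So $T_{\bp,n}$ joins $i$ to $i'$, and $\Gamma$ joins its ends like a crossing. Thus $K(\bp,n)$ has as many components as the closure of $\sigma_2^{-1}\sigma_1^2\sigma_2^2\sigma_1^3$, namely one.

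The newly closed arc in $p\star T$ passes on the same side of the right-hand open strand at both of its crossings. Sweeping it across $T$ exhibits $p\star T$ as the Conway sum of $\sigma^p$, a fixed crossing, and $T$. Conway summands can be permuted by mutations.

The left pair always has one incoming and one outgoing end. So, for the color $V$, the operation $p\,\star$ is composition with an endomorphism of $V\otimes V^*$. If $V$ is an exterior or symmetric power of the vector representation of any rank, then $V\otimes V^*$ is multiplicity free, and these endomorphisms commute. This is the argument of \cite{MC}. The writhe and the number of strands visibly do not depend on the order.
\end{proof}

For $0\le j\le N$, consider the following orderings of the same $2N+1$ letters, where exponents denote repetition:
\[
\bp(N,j)=(-3,3)^{N-j}\,(-3)^{j+1}\,(3)^j .
\]

\begin{theorem}\label{th:main}
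There is a positive integer $c_*$ with the following property. For $N\ge c_*$ and all $n$ sufficiently large in terms of $N$, each set $\Sigma(\bp(N,j),n)$ contains an element of $\C(\mu,U)$ that lies in no $\Sigma(\bp(N,j'),n)$ with $j+c_*\le j'\le N$.
\end{theorem}

Theorem~\ref{th:intro} follows. Take $N=c_*k$ and $K_i=K(\bp(N,c_*i),n)$, and apply \eqref{eq:roots} together with Lemmas~\ref{lem:finite} and~\ref{lem:mutant}.

We first construct an augmentation at $t=0$ whose weight is a constant times $(U/\mu)^n$. We then show that a weight of this form can only arise at $t=0$, where Lemma~\ref{lem:alternate} applies. Both steps use the following description of $\beta_0$.

Consider the pairs $(B,\ell)$ for which (S2), applied five times, and (S1), applied with a move of type $\beta_0$ and weight $\ell$, can produce a state satisfying (S3) on all seven strands. Let $\cZ$ be the set of all their rescalings, where $\ell$ transforms inversely to a weight. This set is constructible and does not depend on $\bp$ or $n$. By Lemmas~\ref{lem:rules} and~\ref{lem:sum},
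\begin{equation}\label{eq:glue}
\Sigma(\bp,n)=\{\mu^nw\ell\ :\ (B,w)\in\St(T_\bp),\ (R^n\cdot B,\ell)\in\cZ\}.
\end{equation}

\subsection{A family of augmentations}
Write $\theta=(U-\mu)/(1-\mu)$. At the zero datum on two strands, $(G,G^{-1})$ is a move for every $G\in GL_2(F)$. We denote it simply by $G$.

\begin{lemma}\label{lem:Gamma}
There is a matrix $G_0$ with no zero entries and with $\det G_0=\theta/\mu$, whose state is a state of $\Gamma$ of weight $\mu$.
\end{lemma}
\begin{proof}
Take a state $B$ of $\sigma$ with $s=1-\mu-U/\mu$. Then $B_{1'2}=1-\mu-s=U/\mu$ and $B_{21'}=U-\mu+\mu s=-\mu^2$. In the state $(R/\mu)\cdot B$ of $\Gamma$, the entries at $(1,2)$ and $(2,1)$ are
\[
\phi_1(M_{1'}v_2)=a_{12}-U^{-1}Y_1B_{1'2}=0,\qquad \phi_2(M_{1'}^{-1}v_1)=-\mu a_{21}+\mu^{-1}B_{21'}X_1=0 .
\]
So its bottom datum is zero. By \eqref{eq:resolution}, the matrix $v'E'^{-1}$ composed with the top functionals is the scalar $U-\mu$. Hence $\hat A'=(U-\mu)E'$ on the open strands, and the top datum is zero too.

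The state is therefore that of the matrix $G_0$ expressing the top functionals in terms of the bottom ones. It satisfies $(G_0)_{11}(G_0)_{22}/\det G_0=t/t_0$. Since $t=-\mu s$ is neither $0$ nor $t_0$, no entry of $G_0$ vanishes. Finally $(1-\mu)^2(G_0)_{11}(G_0)_{22}=X_1X_2=-s$, which gives the determinant.
\end{proof}

\begin{lemma}\label{lem:family}
Let $B(r)$ have left type $\sY$ and right type $\sX$, and put $\ell_0=-\mu^8/\theta$. Then $(B(r),\ell_0)\in\cZ$ for all but finitely many $r$.
\end{lemma}
\begin{proof}
At a two-strand datum $(a_{12},a_{21})=(e,0)$, we have the move $S_b$ with $P=Q^{-1}=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$. It fixes the datum, and $\sigma^2=S_e$ there. The composite $S_b\sigma$ has $d=d'=1$ and
\begin{equation}\label{eq:Sb}
X_1=Y_2=0,\qquad Y_1=\mu e-(U-\mu)b,\qquad X_2=e+(1-\mu)b .
\end{equation}
The linear map $(e,b)\mapsto(Y_1,X_2)$ is invertible, because $\mu^2\ne U$.

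On three strands, take a datum whose only nonzero entries form the column $\xi=(a_{13},a_{23})^T$. Let $G\in GL_2(F)$, and consider the word
\[
(S_b\sigma)_{23}\ \ \sigma_2^{-1}\ \ G_{(12)}\ \ \sigma_2^2\ \ (\theta G^{-1})_{(12)}\ \ \operatorname{diag}(1,1,\theta),
\]
where the subscripts indicate the strands. The letter $\sigma_2^2$ acts as $S_{b_1}$ with $b_1=(G\xi)_2$. With $\mathbf e=(0,1)^T$, the total matrix is
\[
P=\theta\mat{I}{b\mathbf e+b_1G^{-1}\mathbf e}01 .
\]
By Lemma~\ref{lem:closed}, the word is closed exactly when
\[
\xi=\eta\,(b\mathbf e+b_1G^{-1}\mathbf e),\qquad\text{where }\eta=\frac{(U-\mu)(1-\mu)}{\mu(1-U)}\neq0,1 .
\]
This has the solution $b_1=\eta bG_{22}/(1-\eta)$, for which
\begin{equation}\label{eq:ratio}
e=a_{23}=\eta b\Big(1+\frac{\eta}{1-\eta}\,G_{22}(G^{-1})_{22}\Big).
\end{equation}

The products $D_2G_0D_1G_0D_0$, with $D_i$ diagonal, form a dense constructible subset of $GL_2$. Indeed, the invariant $G_{11}G_{22}/\det G$ classifies generic double cosets of the diagonal group, and it is nonconstant on the matrices $G_0\operatorname{diag}(u,1)G_0$. At the zero datum, $\sigma_1$ acts by the permutation matrix. So for $G$ in a dense open set, we can write the letter $G$ as such a product, and the letter $\theta G^{-1}$ as such a product followed by $\sigma_1$.

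On this open set, $G_{22}(G^{-1})_{22}$ takes all but finitely many values. By \eqref{eq:Sb} and \eqref{eq:ratio}, we can then choose $G$ and $b$ so that $S_b\sigma$ has state $B(r)$, for all but finitely many $r$.

Replace the four letters $G_0$ in turn by $\Gamma_1,\dots,\Gamma_4$, using Lemma~\ref{lem:pass}, Lemma~\ref{lem:Gamma} and Corollary~\ref{cor:replace}. Then carry $S_b\sigma$ to the strands $6,7$ by $\epsilon$, and permute the word cyclically. The result is closed, and consists of $S_b\sigma$ followed by a move of type $\beta_0$.

The diagonal moves on strands $1,2$ have total determinant $-\theta^2/(\det G_0)^4$. The third strand contributes $\theta$, and the copies of $\Gamma$ contribute $\mu^4$. The weight is the product of these, which is $\ell_0$.
\end{proof}

\subsection{Heights}
Let $\hgt$ be the Weil height on $F=\overline{\Bbbk(\mu)}$: if $u$ lies in a finite extension $F_1$ of $\Bbbk(\mu)$, then $\hgt(u)$ is its number of poles divided by $[F_1:\Bbbk(\mu)]$. It vanishes on $\Bbbk$. We use the following standard facts \cite{La83}.
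\begin{itemize}
\item We have $\hgt(u^n)=|n|\hgt(u)$ and $\hgt(uv)\le\hgt(u)+\hgt(v)$.
\item If $u,v$ are functions on an irreducible curve over $F$ and $u$ is nonconstant, then $\hgt(v)\le c\,(\hgt(u)+1)$ at all but finitely many points, for some constant $c$.
\end{itemize}
We also use Lang's theorem \cite{La60}: an irreducible curve in $(F^\times)^2$ containing infinitely many points of a finitely generated subgroup satisfies an equation $y^i\ell^j=\mathrm{const}$ with $(i,j)\ne(0,0)$.

\begin{lemma}\label{lem:height}
Let $Z\subset(F^\times)^3$ be constructible, with coordinates $(z,y,\ell)$, and put $Z_n=Z\cap\{y=z^n\}$. Suppose that $\ell$ takes finitely many values on each $Z_n$, for $n\ge1$. Then there are finitely many irreducible \emph{exceptional} curves, each with $z$ constant and $y$ nonconstant, outside of which $\hgt(\ell)$ is bounded on $\bigcup_nZ_n$.
\end{lemma}
\begin{proof}
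We may ignore finitely many $n$, and assume that $Z$ is irreducible and locally closed. The case of a point is clear. If $\dim Z=3$, then $Z_n$ is dense in the surface $y=z^n$ for large $n$, contrary to the hypothesis.

Suppose that $Z$ is open in an irreducible surface $\Phi=0$, and that $Z_n\neq\emptyset$. Each component of $Z_n$ has positive dimension, and $\ell$ has a constant value $\ell_1$ on it. So $\Phi(z,z^n,\ell_1)$ vanishes identically in $z$. For $n>\deg\Phi$ this forces $\Phi(z,y,\ell_1)\equiv0$. Thus $\ell$ is constant on $Z$.

Suppose that $Z$ is a curve. If $z$ is nonconstant, then $n\hgt(z)=\hgt(y)\le c(\hgt(z)+1)$ at all but finitely many points of $\bigcup_n Z_n$. For $n\ge2c$ this bounds $\hgt(z)$, and hence $\hgt(\ell)$. If $z$ and $y$ are both constant, the hypothesis forces every $Z_n$ to be empty. In the remaining case the curve is exceptional.
\end{proof}

\begin{lemma}\label{lem:exclude}
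There are a constant $c_0$ and a finite set $\mathcal L\subset F^\times$, both independent of $\bp$, with the following property. Suppose that $\ord\kappa>c_0$, and that $\kappa\,(U/\mu)^n\in\Sigma(\bp,n)$ for infinitely many $n$. Then $\kappa/\kappa(B,w)\in\mathcal L$ for some $(B,w)\in\St(T_\bp)$ with $t=0$.
\end{lemma}
\begin{proof}
By \eqref{eq:glue}, for infinitely many $n$ there are $(B,w)\in\St(T_\bp)$ and $\ell$ with
\begin{equation}\label{eq:solution}
(R^n\cdot B,\ell)\in\cZ,\qquad w\ell=\kappa z_0^{-n}.
\end{equation}
Since $\hgt(z_0)>0$, the height of $\kappa z_0^{-n}$ tends to infinity. We pass to infinite subsets of $n$ without comment.

\emph{Step 1: the eigenvalues of $R$ are distinct.}
Otherwise $R^n$ is a scalar multiple of $1+n\mathcal N$, where $\mathcal N$ is nilpotent and depends only on $B$. Consider the pairs $(u,w\ell)$ with $((1+u\mathcal N)\cdot B,\ell)\in\cZ$, as $(B,w)$ runs over all states of $T_\bp$ with a repeated eigenvalue. They form a constructible subset of the plane. Its fibers over positive integers $u$ are finite by Lemma~\ref{lem:finite}, so it lies in a finite union of curves. Integers have height zero, so the second coordinate has bounded height on those fibers. This contradicts \eqref{eq:solution}.

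\emph{Step 2: the state can be fixed.}
Choose an eigenvalue $x$ of $R$ and put $z=x^2/U$. Let $\Theta(y)$ act by $y$ on the $x$-eigenline and by $1$ on the other eigenline. Then $R^n$ is a scalar multiple of $\Theta(z^n)$. Define a constructible set by
\[
Z_\bp=\{(z,y,w\ell):(B,w)\in\St(T_\bp),\ x\ne U/x,\ (\Theta(y)\cdot B,\ell)\in\cZ\},
\]
where $x$ runs over both eigenvalues. By \eqref{eq:glue} and Lemma~\ref{lem:finite}, it satisfies the hypothesis of Lemma~\ref{lem:height}.

So the points $(z,z^n,\kappa z_0^{-n})$ given by \eqref{eq:solution} lie on one exceptional curve, and we may assume that $x$ does not depend on $n$. By Lang's theorem, this curve satisfies $y^i\ell^j=\mathrm{const}$, and $j\neq0$ because $y$ is nonconstant. Replacing $(i,j)$ by a multiple, we get
\begin{equation}\label{eq:dependent}
z^i=z_0^j,\qquad i,j\neq0 .
\end{equation}
In particular $\hgt(z)>0$. By \eqref{eq:t}, the value $t=t_0$ would give $z=U^{\pm1}$, so $t\neq t_0$. By Lemma~\ref{lem:integral}, we may now assume that $(B,w)$ does not depend on $n$.

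\emph{Step 3: $t=0$.}
Suppose that $t\neq0$. By \eqref{eq:dependent}, $x$ is a unit of $\cO$. By \eqref{eq:t}, the reduction of $t$ is $-(\bar x-1)(\bar x-U)/\bar x$, where the bar denotes reduction.

If this vanishes, we may assume that $\bar x=1$, after exchanging the eigenvalues. Reducing \eqref{eq:dependent} then gives $i=j$. So $x/\mu$ is a root of unity that reduces to $1$. This means $x=\mu$ and $t=0$, which we excluded. Hence $t$ is a unit, and so is $t-t_0$, since $\ord t_0=1$.

Let $(B_0,1)$ be a state of $T_\emptyset=\sigma^2$ with the same $t$ and with $a_{12}=1$. Take $(B,w)$ as in Lemma~\ref{lem:integral}, and rescale it by units so that its $X_i,Y_i$ agree with those of $B_0$. By \eqref{eq:R}, the two transfer matrices then differ by an element of $GL_2(\cO)$ commuting with $R$. So $(B,w)$ is a rescaling of $(\Theta(y_1)\cdot B_0,w_1)$ for some units $y_1,w_1$. It follows that
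\[
(z,\ y_1z^n,\ \kappa z_0^{-n}/w_1)\in Z_\emptyset
\]
for infinitely many $n$.

By \eqref{eq:dependent}, infinitely many of these points lie on an irreducible curve $\mathcal C$ on which $z$ and $y^i\ell^j$ are constant. As $Z_\emptyset$ is constructible, it contains all but finitely many points of $\mathcal C$. The curve meets $y=z^m$ for every $m$, at points where $\hgt(\ell)$ tends to infinity with $m$. So $\mathcal C$ is one of the finitely many exceptional curves of $Z_\emptyset$.

All points of $\mathcal C$ with $\ord y=0$ have the same value of $\ord\ell$, and this value is $\ord\kappa$. Let $c_0$ exceed the finitely many numbers that arise in this way from exceptional curves of $Z_\emptyset$. It does not depend on $\bp$, and $\ord\kappa>c_0$ gives a contradiction.

\emph{Step 4: the finite set.}
Rescale $(B,w)$ to $(B(r_1),\kappa')$, where $\kappa'=\kappa(B,w)$. By \eqref{eq:twist0} and \eqref{eq:solution}, we have $(B(z_0^{\pm n}r_1),\kappa/\kappa')\in\cZ$ for infinitely many $n$.

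Consider the constructible set $\{(r,\ell):(B(r),\ell)\in\cZ\}$. It is not dense in the plane, since otherwise $\Sigma(\bp,n)$ would be infinite for large $n$. So the line $\ell=\kappa/\kappa'$ is a component of its closure. There are four such sets, one for each choice of types, and none depends on $\bp$. Let $\mathcal L$ consist of the values of $\ell$ on the horizontal lines among the components of their closures.
\end{proof}

\subsection{Comparison}
Label the letters $2,p_1,\dots,p_{2N+1}$ of $T_{\bp(N,j)}$ by $\sX,\sY,\sX,\dots,\sY$. By Lemma~\ref{lem:alternate}, this gives a state with left type $\sY$ and right type $\sX$. Let $\kappa_j$ be its reduced weight. By \eqref{eq:twist0} and Lemma~\ref{lem:family},
\[
\ell_0\kappa_j\,(U/\mu)^n\in\Sigma(\bp(N,j),n)
\]
for all large $n$. This element lies in $\C(\mu,U)$. For $j=0$, for instance, it is
\[
-\mu^7\,(U/\mu)^{2N+1+n}\,(1-\mu)^{2N+3}\,(U-\mu)^{-2N-2}.
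\]
For every $j$ we have $\ord(\ell_0\kappa_j)=2N+3$, and we take $N$ so large that this exceeds $c_0$.

Suppose that the same element lies in $\Sigma(\bp(N,j'),n)$ for infinitely many $n$. By Lemma~\ref{lem:exclude}, some labeling of $\bp(N,j')$ has a reduced weight $\kappa'$ with $\kappa_j/\kappa'\in\ell_0^{-1}\mathcal L$. Let $o$ be the number of its labels $0$, and let $u$ be the number of letters $-3$ labeled $\sX$. By the table in Lemma~\ref{lem:alternate},
\[
\kappa'=\pm\mu^{\gamma}\,U^{2N+1+2u}\,(1-\mu)^{\alpha}\,(U-\mu)^{-\alpha'},\qquad \alpha+\alpha'=4N+3-2o,
\]
for some integers $\gamma,\alpha,\alpha'$. The same formula holds for $\kappa_j$, with $o=0$ and with $\lfloor(j+1)/2\rfloor$ in place of $u$.

The elements $\mu$, $U$, $1-\mu$ and $U-\mu$ are multiplicatively independent, and $\mathcal L$ is finite. So there is a constant $c_1$, independent of $N,j,j'$, such that
\[
o\le c_1,\qquad u\le\tfrac12(j+1)+c_1 .
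\]
On the other hand, $\bp(N,j')$ contains $j'+1$ consecutive letters $-3$, and their nonzero labels alternate. Hence $u\ge\frac12(j'-o)$. Together these inequalities give $j'-j\le3c_1+1$.

Any integer $c_*>\max(c_0,3c_1+1)$ therefore has the required property. This proves Theorem~\ref{th:main}, and with it Theorem~\ref{th:intro}. \qed

\subsection{The evaluation map}
The map $\ev$ of \cite[\S2.6]{WZ} evaluates a web after specializing its formal color to an integer $m$.

\begin{theorem}\label{th:ev}
If $K$ is the closure of $\sigma_2^3\sigma_1^3$, then $\ev$ is not injective on $\mathsf H_q(K)$.
\end{theorem}
\begin{proof}
For $i=1,2$, let $\omega_i\in\mathsf H_q(K)$ be the closed braid with two opposite light rungs inserted between the strands $i$ and $i+1$, above the braid. These rungs are $\gamma_{i,i+1}\gamma_{i+1,i}$ in the notation of \cite{WZ}.

For the color $V=\bigwedge^m$, the rungs give an endomorphism $u$ of $V\otimes V$ that does not depend on $i$. Each partial trace of an endomorphism of $V\otimes V$ is a scalar. So both webs evaluate to $\tr_q(u\sigma^3)\tr_q(\sigma^3)/\dim_qV$, and $\ev(\omega_1)=\ev(\omega_2)$.

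The isomorphism of \cite[\S3.2]{WZ} takes the class of $\omega_i$ at $q=1$ to $a_{i,i+1}a_{i+1,i}$. It is thus enough to find an augmentation on which these two products differ.

For $\sigma^3$, the rows of $PA$ are proportional to those of $\hat A$ when
\[
(f_3-1)(U-\mu)+\mu sf_3=0.
\]
This quadratic in $s$ has two distinct roots $s_1,s_2$, at which $sf_3\ne0$. By Lemma~\ref{lem:closed}, each gives a closed move of type $\sigma^3$. Regard the second as having one open strand. By (S3), its state is a rescaling of the state of the identity move. Corollary~\ref{cor:replace} inserts it on the last strand of the first. This gives an augmentation of $K$ with $a_{12}a_{21}=s_1$ and $a_{23}a_{32}=s_2$.
\end{proof}

\section*{Index of notation}
\noindent
\begin{tabular}{ll}
$\Sigma(\beta)$ & Weights of closed moves of type $\beta$ (\S2.1).\\
$B,\ B^\vee,\ \St(T)$ & A state, its companion, and the weighted states of a tangle (\S2.2).\\
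$X_i,\ Y_i,\ R,\ t,\ \cT$ & Entries, monodromy, trace parameter and transfer matrix (\S2.3).\\
$p\star T,\ T_\bp$ & Adding a twist region (\S2.3), and the resulting chain (\S2.4).\\
$\kappa(B,w),\ B(r),\ z_0$ & Reduced weight and normal form at $t=0$, and $\mu^2/U$ (\S2.4).\\
$K(\bp,n),\ \cZ$ & The knots, and the states accepted by $\beta_0$ (\S3.1).
\end{tabular}

\end{document}
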